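\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{df}{Definition}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lm}[df]{Lemma}
\newtheorem{prop}[df]{Proposition}
\newtheorem*{cor}{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[df]{Remark}

\newcommand{\gt}{\mathfrak}
\newcommand{\fk}{\Bbbk}
\newcommand{\FF}{{\mathbb F}_2}
\newcommand{\KK}{{\mathbb K}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\rH}{{\rm H}}
\newcommand{\nr}{{\rm nr}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\PGL}{{\rm PGL}}
\newcommand{\SO}{{\rm SO}}
\newcommand{\Or}{{\rm O}}
\newcommand{\Mat}{{\rm Mat}}
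\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Quot}{Quot}

\begin{document}

\title[Non-rational fields of invariants]{Non-rational fields of invariants of connected groups \\ and Dixmier's fourth problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Enveloping algebra, Coadjoint representation, Rationality problem, Unramified cohomology}
\subjclass[2020]{17B35, 14E08, 14L30, 12G05}

\begin{abstract}
Let $\fk$ be an algebraically closed field of characteristic zero. In 1974 Dixmier asked whether the centre of the enveloping skew field of a finite-dimensional Lie algebra is always purely transcendental over $\fk$. We show that it need not even be stably rational. To this end we construct a connected algebraic group $G$ and a $G$-module $V$ such that $\fk(V)^G$ has a non-zero unramified cohomology class of degree $4$. This also gives a negative answer to the rationality problem for linear actions of connected groups. The group $G$ is not reductive.
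\end{abstract}

\maketitle

\section*{Introduction}

This paper is concerned with the birational type of the space of generic coadjoint orbits of a connected algebraic group. Throughout, $\fk$ is an algebraically closed field of characteristic zero, and all other fields, except $\FF$, contain $\fk$. Algebraic groups are linear, and Lie algebras and modules are finite-dimensional. We first fix the terminology.

\begin{df}
A finitely generated extension $K$ of $\fk$ is {\it rational} if it is purely transcendental. It is {\it stably rational} if $K(t_1,\ldots,t_m)$ is rational for some independent variables $t_i$.
\end{df}

For a Lie algebra $\gt q$, let $\cU(\gt q)$ be its enveloping algebra and $\cD(\gt q)$ the skew field of fractions of $\cU(\gt q)$. The centre of a ring $\cA$ is denoted by $\cZ\cA$. The fourth problem in the list that closes Dixmier's book \cite{dix} asks whether the field $\cZ\cD(\gt q)$ is always rational. We answer it in the negative.

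\begin{thm}\label{main}
There is an algebraic Lie algebra $\gt q$ with $\gt q=[\gt q,\gt q]$ such that the field
$$
\cZ\cD(\gt q)=\Quot\cZ\cU(\gt q)\cong\fk(\gt q^*)^{\gt q}
$$
is not stably rational.
\end{thm}

Behind this theorem stands a result in invariant theory. For a field $K$, write $\rH^n(K)$ for the Galois cohomology group $\rH^n(K,\mathbb Z/2)$. A discrete valuation $\nu\colon K^\times\to\mathbb Z$, trivial on $\fk$ and with residue field $\kappa$, defines a residue map $\partial_\nu\colon\rH^n(K)\to\rH^{n-1}(\kappa)$.

\begin{df}
A class in $\rH^n(K)$ is {\it unramified} if it is annihilated by all the maps $\partial_\nu$. The unramified classes form a group $\rH^n_{\nr}(K)$.
\end{df}

If $K$ is stably rational, then $\rH^n_{\nr}(K)=0$ for all $n>0$, see \cite[\S 1]{cto}.

\begin{thm}\label{main2}
There are a connected algebraic group $G$ and a $G$-module $V$ such that
$$
\rH^4_{\nr}\bigl(\fk(V)^G\bigr)\ne0 .
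$$
In particular, $\fk(V)^G$ is not stably rational. One can choose $G$ and $V$ so that $\gt g=\Lie G$ satisfies
\begin{equation}\label{cond}
\gt g=[\gt g,\gt g],\qquad V^{\gt g}=0,\qquad \gt g_v=0\ \text{ for some } v\in V.
\end{equation}
\end{thm}

Dixmier's question has a positive answer for semisimple and for solvable Lie algebras, see \cite{dix}. The same holds for all Lie algebras of dimension at most $8$, for algebraic Lie algebras of dimension $9$, and for algebraic Lie algebras with a polynomial Poisson semi-centre; see Ooms \cite{ooms}, where further cases are surveyed. Rationality of $\cZ\cD(\gt q)$ is a part of the Gelfand--Kirillov conjecture. That conjecture was disproved by Alev, Ooms, and Van den Bergh \cite{aov}, and for many simple Lie algebras by Premet \cite{pre}. Neither argument yields a non-rational centre.

Finite linear groups with non-rational fields of invariants were discovered by Saltman \cite{sal} and studied further by Bogomolov \cite{bog}. For a connected solvable group, $\fk(V)^G$ is rational by a theorem of Miyata \cite{miy}. Whether this is so for every connected group is a long-standing question, see \cite[\S 2.9]{pv} and \cite{cts}. To the best of our knowledge, no counterexample over an algebraically closed field was known. Our group is not reductive, and its generic stabiliser is a non-trivial finite group. Thus Theorem~\ref{main2} does not decide the two narrower problems in which $G$ is required to be reductive or the action to be generically free.

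The starting point is the reduction that Vinberg and Yakimova \cite{vy}, following Sadetov \cite{sad} and Bolsinov \cite{bol}, use to construct complete commutative families. One restricts linear functions to a commutative ideal and passes to the stabiliser of a generic restriction. For counting commuting functions, only the Lie algebra of this stabiliser matters. The field of invariants also depends on its group of components. We arrange for the reduction to lead from a connected group to a central quotient $\Gamma$ of a power of ${\rm S}(\Or_2\times\Or_2\times\Or_2)$, see Sections~\ref{ideal} and~\ref{geom}.

The rest of the paper produces an unramified class for a suitable $\Gamma$. Imposing linear relations on Brauer classes by means of a central quotient is an idea of Saltman and Bogomolov; see also \cite{cr}. The use of Pfister quadrics and exterior algebra in Section~\ref{test} comes from Colliot-Th\'el\`ene and Ojanguren \cite{cto} and from Peyre \cite{pey}. The new point is that a single relation between three discriminants, the one imposed by $\SO_6$, suffices to force all residues to vanish. This is shown in Sections~\ref{aux} and~\ref{proof}.

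\section{Commutative ideals and enveloping skew fields}\label{ideal}

Let $G$ be a connected algebraic group and $V$ a $G$-module. Form the algebraic Lie algebra $\gt q=\gt g\ltimes V^*$, in which $V^*$ is a commutative ideal. Then $\gt q^*=\gt g^*\oplus V$. The field $\KK:=\fk(V)=\Quot\cS(V^*)$ is contained both in $\fk(\gt q^*)$ and in $\cD(\gt q)$.

The first lemma is the reduction of \cite[Section~4]{vy} in the case of a semi-direct product, where it goes back to Ra\"{\i}s \cite{rais}. The second one is its non-commutative counterpart, cf. \cite{aov}. We include the short proofs.

\begin{lm}\label{com}
For $v\in V$, the orbits of the vector group $\exp(V^*)$ on $\gt g^*\times\{v\}$ are the fibres of the restriction map to $(\gt g_v)^*$. If $\gt g_v=0$ for some $v$, then $\fk(\gt q^*)^{\gt q}=\KK^G$.
\end{lm}

\begin{proof}
The element $\exp(\eta)$, $\eta\in V^*$, fixes $v$ and shifts $\gamma\in\gt g^*$ by the linear function $\xi\mapsto-\eta(\xi v)$. These functions fill $\Ann(\gt g_v)$. If $\gt g_v=0$ for some $v$, then this holds on an open subset of $V$. Hence the rational invariants of $\exp(V^*)$ form the field $\KK$.
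\end{proof}

\begin{lm}\label{com2}
If $\gt g_v=0$ for some $v\in V$, then $\cZ\cD(\gt q)=\KK^G$ and $\cZ\cU(\gt q)=\fk[V]^G$.
\end{lm}

\begin{proof}
Let $\xi_1,\ldots,\xi_n$ be a basis of $\gt g$. By the assumption, the corresponding derivations of $\KK$ are linearly independent over $\KK$. Let $\cA\subset\cD(\gt q)$ be the subring generated by $\KK$ and $\gt g$. The ordered monomials in the $\xi_i$ form a basis of $\cA$ as a left $\KK$-space.

Suppose that $a\in\cA$ has degree $d>0$ in the $\xi_i$, with leading form $\sigma\in\KK\otimes\cS^d(\gt g)$. For $f\in\KK$, the commutator $[a,f]$ has degree at most $d-1$, and its component of degree $d-1$ equals
$$
\sum_i(\xi_i f)\,\frac{\partial\sigma}{\partial\xi_i}.
$$
By the linear independence, this is non-zero for some $f$. Hence the centraliser of $\KK$ in $\cA$ is $\KK$. It also follows that a non-zero two-sided ideal of $\cA$ contains a non-zero element of $\KK$, so $\cA$ is simple.

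If $c\in\cZ\cD(\gt q)$, then $\{a\in\cA\mid ca\in\cA\}$ is a non-zero two-sided ideal. Therefore $c\in\cA$, and then $c\in\KK^{\gt g}=\KK^G$. The opposite inclusion is clear. Finally, $\cU(\gt q)\cap\KK=\fk[V]$.
\end{proof}

\begin{prop}\label{implies}
Theorem~\ref{main2} implies Theorem~\ref{main}.
\end{prop}

\begin{proof}
Take $G$ and $V$ from Theorem~\ref{main2} and set $\gt q=\gt g\ltimes V^*$. Since $V^{\gt g}=0$, we have $[\gt g,V^*]=V^*$, and hence $\gt q=[\gt q,\gt q]$. By Lemmas~\ref{com} and~\ref{com2}, both $\cZ\cD(\gt q)$ and $\fk(\gt q^*)^{\gt q}$ coincide with $\fk(V)^G$. The numerator and the denominator of a rational invariant, written in lowest terms, are semi-invariants. As $G$ has no non-trivial characters, $\fk(V)^G=\Quot\fk[V]^G=\Quot\cZ\cU(\gt q)$.
\end{proof}

\section{Geometric realisation and consequences}\label{geom}

Let $J$ be a non-empty finite set, $I:=J\times\{1,2,3\}$, and $L:=\GL_2^{\,I}$. We identify the character group of the central subgroup $C:=\{\pm1\}^I\subset L$ with $\FF^I$. Set
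$$
H_0:=\{(g_1,g_2,g_3)\in\Or_2^{\,3}\mid\det g_1\det g_2\det g_3=1\},\qquad H:=H_0^J .
$$
Then $C\subset H\subset L$.

\begin{df}\label{gamma}
For a subspace $R\subset\FF^I$, let $Z\subset C$ be the common kernel of the characters in $R$. We set $\Gamma(J,R):=H/Z$.
\end{df}

A module over an algebraic group is {\it generically free} if the points of a dense open subset have trivial stabilisers. Although $\Gamma(J,R)$ is disconnected, its invariants are those of a connected linear group.

\begin{prop}\label{real}
Let $\Gamma=\Gamma(J,R)$. There are a connected algebraic group $G$, a $G$-module $V$ satisfying \eqref{cond}, and a generically free $\Gamma$-module $W'$ such that $\fk(V)^G\cong\fk(W')^\Gamma$.
\end{prop}

\begin{proof}
Choose a faithful $L/Z$-module $W_0$ having no non-zero $\SL_2^{\,I}$-fixed vectors. For instance, tensor any faithful module with a sufficiently large irreducible module of one of the quotients $\PGL_2$ of $L/Z$. Let $L/Z$ act on $W:=\End(W_0)$ by left multiplication.

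Let $P\subset\GL_6$ be the group of block upper triangular matrices with three diagonal blocks of size $2$. Set $\hat G:=(\SO_6\times P)^J$. The diagonal blocks and their determinants give surjective homomorphisms
$$
\hat G\longrightarrow L\longrightarrow T:=\GL_1^{\,I}.
$$
In particular, $W$ is a $\hat G$-module. Let $\hat G$ act on $M:=\Mat_6^{\,J}$ factor by factor, by the rule $(s,p)\cdot m=smp^{-1}$. We define
$$
G:=\Ker(\hat G\to T),\qquad V:=M\oplus W .
$$
The group $G$ is a power of $\SO_6\times(\SL_2^{\,3}\ltimes P^u)$, where $P^u$ is the unipotent radical of $P$. Hence $G$ is connected and $\gt g=[\gt g,\gt g]$. Clearly $V^{\gt g}=0$.

An orthogonal matrix that preserves a subspace also preserves its orthogonal complement. So $\SO_6\cap P=H_0$, embedded block diagonally. Let $e\in M$ be the tuple of identity matrices. Its stabiliser in $\hat G$ is mapped isomorphically onto $H\subset L$. Since $\dim\SO_6+\dim P-\dim H_0=15+24-3=36$, the orbit $\hat Ge$ is open in $M$. The stabiliser of $(e,{\rm id})\in V$ is the finite group $Z$. This proves \eqref{cond}.

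Recall that if a group $A$ acts on irreducible varieties $X$ and $Y$, and the orbit $Ax$ is dense in $X$, then $\fk(X\times Y)^A\cong\fk(Y)^{A_x}$. We apply this to the $\hat G$-variety $M\times W\times T$ twice, with $X=T$ and with $X=M$, and obtain
$$
\fk(V)^G\cong\fk(M\times W\times T)^{\hat G}\cong\fk(W\times T)^H .
$$
The torus $T$ is an open subset of the $L$-module $W_1:=\bigoplus_{i\in I}\det_i$, on which $C$ acts trivially. Thus $W':=W\oplus W_1$ is a $\Gamma$-module, and $\Gamma$ acts freely on its open subset $\GL(W_0)\times W_1$.
\end{proof}

\begin{rmk}
In terms of $\gt q=\gt g\ltimes(M^*\oplus W^*)$, we have performed two steps of the induction of \cite{vy}. The step along $M^*$ makes the group disconnected. The step along $W^*$ leaves only the finite stabiliser $Z$. This subgroup is normal in $H$, but if $Z\ne\{1\}$, it is usually not normal in $G$.
\end{rmk}

We will prove Theorem~\ref{main2} with the pair $(G,V)$ of Proposition~\ref{real} for particular $J$ and $R$. Its explicit form gives a little more information.

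\begin{cor}
In Theorem~\ref{main}, one can choose $\gt q$ so that $\cZ\cU(\gt q)$ is finitely generated. Moreover, for this $\gt q$ and every commutative Lie algebra $\gt a$, the skew field $\cD(\gt q\oplus\gt a)$ is not a Weyl skew field over a rational extension of $\fk$.
\end{cor}

\begin{proof}
The unipotent radical $(P^u)^J$ of $G$ acts trivially on $W$, and $\fk[\Mat_6]^{P^u}$ is finitely generated by \cite{hm}. Since $G/(P^u)^J$ is reductive, $\cZ\cU(\gt q)=\fk[V]^G$ is finitely generated. By Lemma~\ref{com2} applied to $V\oplus\gt a^*$, the centre of $\cD(\gt q\oplus\gt a)$ is purely transcendental over $\fk(V)^G$. Hence it is not rational.
\end{proof}

\section{The test field}\label{test}

For $a\in K^\times$, let $(a)$ be its class in $\rH^1(K)=K^\times/K^{\times2}$. A product of $n$ such classes is called a {\it symbol} in $\rH^n(K)$. The ring $\rH^*(K)$ is commutative, and $(a)(a)=(a)(-1)=0$, because $-1$ is a square in $\fk$. We rely on the following known results.

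\begin{itemize}
\item[({\sf A})] (Voevodsky \cite{voe}.) The ring $\rH^*(K)$ is the quotient of the exterior algebra of the $\FF$-space $\rH^1(K)$ by the ideal generated by the elements $(a)\wedge(1-a)$ with $a\ne0,1$.
\item[({\sf B})] (Orlov, Vishik, and Voevodsky \cite[Theorem~2.1]{ovv}.) Let $s\in\rH^4(K)$ be a non-zero symbol and $X$ its norm quadric. Then the kernel of $\rH^4(K)\to\rH^4(K(X))$ is $\{0,s\}$.
\item[({\sf C})] (Albert, see \cite[Chapter~III, \S 4]{lam}.) If two symbols in $\rH^2(K)$ add up to a symbol, then they can be written as $(c)(d)$ and $(c)(d')$. In particular, their product is zero.
\item[({\sf D})] (\cite[Part~I, \S 7]{gms}.) The kernel of $\partial_\nu$ is a subring of $\rH^*(K)$. If $a_2,\ldots,a_n$ are units for $\nu$, with images $\bar a_i$ in the residue field, then
$$
\partial_\nu\bigl((a_1)(a_2)\cdots(a_n)\bigr)=\nu(a_1)\,(\bar a_2)\cdots(\bar a_n).
$$
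\item[({\sf E})] (\cite[Part~I, \S 5 and Theorem~12.3]{gms}.) Let $\Gamma$ be an algebraic group and $W'$ a generically free $\Gamma$-module. Suppose that a class $\pi(E)\in\rH^n(K)$ is assigned to each $\Gamma$-torsor $E$ over each field $K$, compatibly with field extensions. If $\pi$ vanishes on the generic torsor over $\fk(W')^\Gamma$, then it vanishes on all torsors.
\end{itemize}

\begin{lm}\label{span}
Let $U$ be a finite-dimensional $\FF$-space and $\omega$ a linear function on $\Lambda^nU$. Then $\Ker\omega$ is spanned by decomposable $n$-vectors.
\end{lm}

\begin{proof}
Let $\omega'$ be a linear function that vanishes on all decomposable elements of $\Ker\omega$. We have to show that $\omega'\in\{0,\omega\}$. Otherwise $\omega'$ and $\omega+\omega'$ are two non-zero multilinear forms on $U$. A vector space is never a union of two proper subspaces. Hence we can choose $x_1,\ldots,x_n$ one after another so that both forms stay non-zero after each substitution. Then $\omega'=1$ and $\omega=0$ on $x_1\wedge\ldots\wedge x_n$, a contradiction.
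\end{proof}

For the rest of the paper, $U$ is an $\FF$-space of dimension $26$ with a non-degenerate alternating form $\theta$. Define a linear function $\Pf\colon\Lambda^4U\to\FF$ by
$$
\Pf(x\wedge y\wedge z\wedge w):=\theta(x,y)\theta(z,w)+\theta(x,z)\theta(y,w)+\theta(x,w)\theta(y,z).
$$

\begin{prop}\label{field}
There are a field $F$, an embedding $U\subset\rH^1(F)$, and a finite-dimensional subspace $U_0\subset\rH^1(F)$ containing $U$ such that
\begin{itemize}
\item[(1)] the kernel of the multiplication map $\Lambda^4U\to\rH^4(F)$ is $\Ker\Pf$;
\item[(2)] $\Ker\Pf\subset R_0\wedge\Lambda^2U_0$, where $R_0$ is the kernel of $\Lambda^2U_0\to\rH^2(F)$.
\end{itemize}
\end{prop}

\begin{proof}
Set $F_0:=\fk(t_1,\ldots,t_{26})$ and identify $U$ with the span of the classes $(t_i)$. Taking iterated residues, we see that $\Lambda^4U\to\rH^4(F_0)$ is injective. By Lemma~\ref{span}, $\Ker\Pf$ has a basis $s_1,\ldots,s_m$ of decomposable vectors.

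Suppose that we have an extension $F_{i-1}$ of $F_0$ for which the kernel of $\Lambda^4U\to\rH^4(F_{i-1})$ is $\langle s_1,\ldots,s_{i-1}\rangle$. The image of $s_i$ is then a non-zero symbol. By ({\sf B}), there is an extension $F_i$ of $F_{i-1}$ for which the kernel is $\langle s_1,\ldots,s_i\rangle$. Thus $F:=F_m$ satisfies (1). For each non-zero $x\in U$, the function $\Pf$ is non-zero on $x\wedge\Lambda^3U$. Hence $U$ embeds into $\rH^1(F)$.

By ({\sf A}), each $s_i$ is a finite sum of elements of the form $(a)\wedge(1-a)\wedge(c)\wedge(d)$ in $\Lambda^4\rH^1(F)$. Let $U_0$ be spanned by $U$ and by all the factors occurring in these sums. Then (2) holds.
\end{proof}

\section{Auxiliary results}\label{aux}

Here we describe the torsors of $\Gamma(J,R)$, compute a residue, and prove a counting lemma for the space $U$.

\begin{df}
A triple $\alpha_1,\alpha_2,\alpha_3\in\rH^2(K)$ is {\it balanced} if one can write $\alpha_i=(e_i)(a_i)$, where $e_i,a_i\in K^\times$ and $e_1e_2e_3$ is a square.
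\end{df}

\begin{lm}\label{tors}
Each $\Gamma(J,R)$-torsor over a field $K$ determines a family $(\alpha_i)_{i\in I}$ in $\rH^2(K)$, compatibly with field extensions. The families obtained in this way are exactly those for which
\begin{itemize}
\item[(a)] the triple $\alpha_{(j,1)},\alpha_{(j,2)},\alpha_{(j,3)}$ is balanced for each $j\in J$;
\item[(b)] $\sum_{i\in I}r_i\alpha_i=0$ for each $r\in R$.
\end{itemize}
\end{lm}

\begin{proof}
The group $N:=\Or_2/\{\pm1\}$ is the normaliser of a maximal torus of $\PGL_2$. In other words, it is the automorphism group of the pair $\fk\times\fk\subset\Mat_2$. Hence an $N$-torsor over $K$ is a quaternion algebra $A$ with an \'etale subalgebra $K[t]/(t^2-e)$. The character $\det\colon N\to\{\pm1\}$ takes this torsor to $(e)$. The connecting map of the central extension $\Or_2\to N$ takes it to the Brauer class $[A]\in\rH^2(K)$, as one sees by comparison with $\GL_2\to\PGL_2$. A quaternion algebra contains $K[t]/(t^2-e)$ if and only if its class equals $(e)(a)$ for some $a$.

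The group $H_0/\{\pm1\}^3$ is the kernel of the product of the three determinants $N^3\to\{\pm1\}$. So a triple of $N$-torsors comes from this group if and only if $e_1e_2e_3$ is a square. It follows that the image of the connecting map
$$
\delta\colon\rH^1(K,H/C)\longrightarrow\rH^2(K,C)=\rH^2(K)^I
$$
consists of the families that satisfy (a).

To a $\Gamma(J,R)$-torsor we assign the value of $\delta$ on the induced $H/C$-torsor. Consider the central extension
$$
1\to C/Z\to\Gamma(J,R)\to H/C\to1 .
$$
An $H/C$-torsor $E$ lifts to $\Gamma(J,R)$ if and only if $\delta(E)$ maps to zero in $\rH^2(K,C/Z)$. The character group of $C/Z$ is $R$, so this condition is (b).
\end{proof}

\begin{lm}\label{res}
Let $\alpha_1,\alpha_2,\alpha_3\in\rH^2(K)$ be a balanced triple and $\rho_i:=\partial_\nu\alpha_i$. Suppose that $\rho_1$, $\rho_2$, $\rho_3$, and $\rho_1+\rho_2+\rho_3$ are all non-zero. Then
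$$
\partial_\nu(\alpha_i\alpha_l)=\rho_1\rho_2\rho_3\quad\text{for some } i\ne l.
$$
\end{lm}

\begin{proof}
Write $\alpha_i=(e_i)(a_i)$ with $e_1e_2e_3$ a square. If $\nu(e_i)$ is even, then we may assume that $e_i$ is a unit. In this case $\rho_i=\nu(a_i)(\bar e_i)$, and $\rho_i\ne0$ gives $\rho_i=(\bar e_i)$. If $\nu(e_i)$ is odd, then we may assume that $a_i$ is a unit, since multiplying $a_i$ by $e_i$ or by a square does not change $\alpha_i$. In this case $\rho_i=(\bar a_i)$.

If all three numbers $\nu(e_i)$ were even, we would get $\rho_1+\rho_2+\rho_3=0$. Hence exactly two of them are odd, say $\nu(e_1)$ and $\nu(e_2)$. Using $(e_2)=(e_1)+(e_3)$, we find
$$
\alpha_1\alpha_2=(e_1)(a_1)(e_2)(a_2)=(e_1)(a_1)(e_3)(a_2).
$$
By ({\sf D}), the residue of this class is $(\bar a_1)(\bar e_3)(\bar a_2)=\rho_1\rho_2\rho_3$.
\end{proof}

For a quadruple $j=(x,y,p,q)$ of vectors of an $\FF$-space, set
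\begin{gather*}
b_1(j):=x\wedge p,\qquad b_2(j):=y\wedge q,\qquad b_3(j):=(x+y)\wedge(p+q),\\
n(j):=b_1(j)+b_2(j)+b_3(j)=x\wedge q+y\wedge p .
\end{gather*}
Then
\begin{equation}\label{skew}
b_i(j)\wedge b_l(j)=x\wedge y\wedge p\wedge q\quad\text{for all } i\ne l .
\end{equation}
Let $\tau(x,y,p,q):=(x,\,q,\,p,\,y+q)$. This linear map has order $3$. It sends the pair $(y,q)$ successively to $(q,y+q)$ and $(y+q,y)$. Therefore
\begin{equation}\label{tau}
b_1(\tau j)=b_1(j),\qquad b_2(\tau j)=b_2(j),\qquad n(j)+n(\tau j)+n(\tau^2j)=0 .
\end{equation}

\begin{df}
Let $\cK\subset\Lambda^2U$ be a subspace. A quadruple $j=(x,y,p,q)\in U^4$ is {\it $\cK$-regular} if $\Pf(x\wedge y\wedge p\wedge q)=1$ and none of $b_1(j)$, $b_2(j)$, $b_3(j)$, $n(j)$ belongs to $\cK$.
\end{df}

\begin{lm}\label{count}
Suppose that $\Pf(b\wedge b')=0$ for all $b,b'\in\cK$. Then there is $j\in U^4$ such that $j$, $\tau j$, and $\tau^2j$ are all $\cK$-regular.
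\end{lm}

\begin{proof}
For $u\in U$, set $U_u:=\{w\in U\mid u\wedge w\in\cK\}$. Let $X$ be the set of all $u$ such that $U_u$ has codimension at most $5$. Take $u,u'\in X$. The subspace $U_u\cap U_{u'}\cap\langle u,u'\rangle^\perp$ has dimension at least $14$, so it is not isotropic. Choose $w,w'$ in it with $\theta(w,w')=1$. Then
$$
0=\Pf(u\wedge w\wedge u'\wedge w')=\theta(u,u').
$$
Thus $X$ spans an isotropic subspace, and $|X|\le2^{13}$.

Let $u,w\in U$ be independent and uniformly distributed, and fix $c\in\Lambda^2U$. For a given $u$, the set of all $w$ with $u\wedge w+c\in\cK$ is either empty or a coset of $U_u$. Hence
\begin{equation}\label{prob}
{\rm Prob}\,(u\wedge w+c\in\cK)\le2^{-13}+2^{-6}.
\end{equation}

Now choose $j=(x,y,p,q)\in U^4$ uniformly at random. By \eqref{tau}, there are eight bivectors to be kept outside $\cK$, namely $b_1(j)$, $b_2(j)$, and $b_3(\tau^kj)$, $n(\tau^kj)$ for $k=0,1,2$. Each $\tau^kj$ is uniformly distributed. So each of the eight has the form $u\wedge w+c$, where $(u,w)$ is uniformly distributed and $c$ is independent of it. By \eqref{prob}, the probability that at least one of them lies in $\cK$ is at most
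$$
8\,(2^{-13}+2^{-6})<1/5 .
$$

On the other hand, $\theta(x,y)=1$ with probability $(1-2^{-26})/2$. In that case we have $\Pf(x\wedge y\wedge p\wedge q)=\theta(p',q')$, where $p'$ and $q'$ are the orthogonal projections of $p$ and $q$ to $\langle x,y\rangle^\perp$. So $\Pf(x\wedge y\wedge p\wedge q)=1$ with probability at least
$$
(1-2^{-26})(1-2^{-24})/4>1/5 .
$$
Since $\tau$ preserves $x\wedge y\wedge p\wedge q$, a required quadruple exists.
\end{proof}

\section{The unramified class}\label{proof}

Let $F$, $U_0$, and $R_0$ be as in Proposition~\ref{field}. Set $J:=U_0^4$. Consider the linear map
$$
\FF^I\longrightarrow\Lambda^2U_0/R_0
$$
that sends the basis vector with index $(j,i)$ to the class of $b_i(j)$. It is surjective, because every decomposable bivector has the form $b_1(j)$. Let $R$ be its kernel and $\Gamma:=\Gamma(J,R)$.

\begin{proof}[Proof of Theorem~\ref{main2}]
By Proposition~\ref{real}, it suffices to show that $\rH^4_{\nr}(\fk(W')^\Gamma)\ne0$ for a generically free $\Gamma$-module $W'$.

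In the present situation Lemma~\ref{tors} reads as follows. A $\Gamma$-torsor $E$ over a field $K$ determines a linear map
$$
\alpha=\alpha_E\colon\ \Lambda^2U_0\longrightarrow\rH^2(K)
$$
such that $\alpha(R_0)=0$ and the triple $\alpha(b_1(j)),\alpha(b_2(j)),\alpha(b_3(j))$ is balanced for each $j\in U_0^4$. Every linear map with these two properties comes from a torsor. Note that $\alpha$ takes decomposable bivectors to symbols.

\smallskip
$\bullet$ \ {\it Construction of the class.}
For $x,y,w\in U_0$, the symbols $\alpha(x\wedge y)$ and $\alpha(x\wedge w)$ add up to the symbol $\alpha(x\wedge(y+w))$. By ({\sf C}), their product is zero. Hence the multilinear map $(x,y,z,w)\mapsto\alpha(x\wedge y)\,\alpha(z\wedge w)$ vanishes whenever two of its arguments coincide. It therefore defines a linear map
$$
\Lambda^4U_0\longrightarrow\rH^4(K),\qquad b\wedge b'\mapsto\alpha(b)\alpha(b')\quad(b,b'\in\Lambda^2U_0).
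$$
This map is zero on $R_0\wedge\Lambda^2U_0$, and so on $\Ker\Pf$, by Proposition~\ref{field}(2). Thus there is a unique class $\pi(E)\in\rH^4(K)$ such that
\begin{equation}\label{pi}
\alpha(b)\,\alpha(b')=\Pf(b\wedge b')\,\pi(E)\quad\text{for all } b,b'\in\Lambda^2U .
\end{equation}
The assignment $E\mapsto\pi(E)$ is compatible with field extensions.

\smallskip
$\bullet$ \ {\it The class is non-zero.}
The multiplication map $\Lambda^2U_0\to\rH^2(F)$ is zero on $R_0$. For $j=(x,y,p,q)$, it takes the bivectors $b_i(j)$ to $xp$, $yq$, and $(x+y)(p+q)$. This triple is balanced, since $x+y+(x+y)=0$. Hence the multiplication map equals $\alpha_{E_0}$ for some $\Gamma$-torsor $E_0$ over $F$. By Proposition~\ref{field}(1), $\pi(E_0)\ne0$. By ({\sf E}), the value of $\pi$ on the generic torsor is a non-zero element of $\rH^4(\fk(W')^\Gamma)$.

\smallskip
$\bullet$ \ {\it The class is unramified.}
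Let $E$ be any $\Gamma$-torsor over a field $K$, and let $\nu$ be a discrete valuation of $K$ trivial on $\fk$. Assume that $s:=\partial_\nu\pi(E)$ is non-zero. Let $\rho$ be the restriction of $\partial_\nu\circ\alpha_E$ to $\Lambda^2U$ and set $\cK:=\Ker\rho$.

If $b,b'\in\cK$, then $\partial_\nu(\alpha(b)\alpha(b'))=0$ by ({\sf D}). Since $s\ne0$, formula \eqref{pi} gives $\Pf(b\wedge b')=0$. So $\cK$ satisfies the assumption of Lemma~\ref{count}.

Let $j\in U^4$ be $\cK$-regular. By \eqref{skew} and \eqref{pi}, the product of any two of the three classes $\alpha(b_i(j))$ equals $\pi(E)$. These classes form a balanced triple, and $\cK$-regularity says that their residues and the sum of their residues are non-zero. Lemma~\ref{res} yields
\begin{equation}\label{s}
s=\rho(b_1(j))\,\rho(b_2(j))\,\rho(b_3(j))=\rho(b_1(j))\,\rho(b_2(j))\,\rho(n(j)).
\end{equation}
The second equality holds because classes of degree one have square zero.

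By Lemma~\ref{count}, we can choose $j$ so that \eqref{s} is valid for $j$, $\tau j$, and $\tau^2j$. Adding up these three equalities and using \eqref{tau}, we get
$$
s=3s=\rho(b_1(j))\,\rho(b_2(j))\,\rho\bigl(n(j)+n(\tau j)+n(\tau^2j)\bigr)=0,
$$
a contradiction. Hence $\pi(E)$ is unramified.

\smallskip
Taking for $E$ the generic torsor, we obtain a non-zero element of $\rH^4_{\nr}(\fk(W')^\Gamma)$.
\end{proof}

\begin{rmk}
The group $G$ and the Lie algebra $\gt q$ obtained above are very large, and we have not tried to make them small.
\end{rmk}

\end{document}
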